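# Symplectic Sums and Calabi–Yau Forms in a Prescribed Cohomology Class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed simply connected spin 6-manifold with torsion-free homology and $b_2=2$ or $3$. This paper shows that every irrational class $a$ with $a^3>0$ and $p_1\cdot a<0$ contains a symplectic form with $c_1=0$. The form is found by writing $X$ as a symplectic sum along a K3 surface.

&nbsp;

A symplectic form on a closed $2n$-manifold determines two pieces of topological data: a homotopy class of almost complex structures and a class $a\in H^2(X;\mathbb R)$ with $a^n>0$. The existence problem asks which data occur. In dimension four, Seiberg–Witten theory excludes many of them. In higher dimensions no further obstruction is known, and there may be none (see [E], [Gh]).

The symplectic sum supplies manifolds with a given fundamental group or given Chern numbers. The existence problem demands more, because the manifold, the almost complex structure and the class are all specified in advance. This paper shows that sums along K3 surfaces can meet all three requirements on a large family of 6-manifolds.

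Our starting point is a feature of the sum that runs through the work of Ionel and Parker [IP]. The cohomology of $Z\#_VY$ depends on how the two sides are matched along $V$, and ruled manifolds can be inserted in the neck between them. We begin with a Fano threefold containing an anticanonical K3 surface $V$. We then alternately blow up a curve in $V$ and lengthen the neck. The cohomology class of the form on $V$ moves along a polygonal path, and any path of classes of positive square is allowed. At the end we sum with a second copy of the Fano threefold.

Three things have to be arranged.

First, the sum must be the given manifold. By Wall's classification this amounts to one identity between integer-valued cubic polynomials. With the right choice of unknowns that identity is linear.

Second, the solution must be integral, while the areas and volumes along the path must be positive. Here the irrationality of $a$ enters. It provides a basis of $H_2(X;\mathbb Z)$ consisting of classes of very small area, and in that basis rounding costs almost nothing.

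Third, the classes of the curves must complete the cohomology of the Fano threefold to a basis of $H^2(V;\mathbb Z)$. Otherwise the sum acquires unwanted homology. This is a problem about the K3 lattice.

Call a real class *irrational* if it is not a real multiple of an integral class.

**Existence Theorem.** *Let $X$ be a closed, oriented, simply connected spin 6-manifold with torsion-free homology and $b_2(X)\in\{2,3\}$. Let $a\in H^2(X;\mathbb R)$ be an irrational class with*
$$a^3>0,\qquad p_1(X)\cdot a<0. \tag{0.1}$$
*Then $X$ carries a symplectic form $\omega$ with $[\omega]=a$ and $c_1(\omega)=0$.*

There is no further condition on the cubic form, on $p_1$, or on $b_3$. On such a manifold $c_1$ determines the homotopy class of an almost complex structure [W, Theorem 9], so both pieces of data are prescribed. The second inequality in (0.1) says that $c_2\cdot a>0$, as holds for Kähler classes on simply connected Calabi–Yau threefolds. In Section 7 we deduce that $X$ is a symplectic Calabi–Yau manifold whenever $p_1\neq0$ and $p_1$ does not divide the cubic form.

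The theorem falls short of solving the existence problem in dimension six. The bound on $b_2$ comes from the rank and signature of the K3 lattice. The construction says nothing about classes with $p_1\cdot a\geq0$ or about $c_1\ne0$, and we do not treat rational classes.

Gompf [Go] and Halic [Ha] used sums to prescribe fundamental groups and Chern numbers. Eliashberg and Murphy [EM] proved an existence h-principle for cobordisms with overtwisted concave boundary. Symplectic 6-manifolds with $c_1=0$ were constructed in [STY], [FP1], [FP2], [Ak] and [BK]; there the diffeomorphism type is an outcome of the construction. Several of our ingredients are borrowed. Gluing two threefolds along an anticanonical K3 surface is familiar from [KN] and [Ty]. Blowing up curves in that surface and matching by lattice isometries are used in [Kov] and [CHNP]. Necks along which the symplectic class follows a non-Kähler path were introduced by McDuff [M] for $T^4$, and by Kotschick [Kot] and Tolman [To] for K3 surfaces. Lengthening the neck is a form of inflation [LM].

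### Contents

1. K3 Surfaces
2. Inflating and Blowing Up
3. The Topology of the Sum
4. Solving the Matching Equation
5. Choosing the Curves
6. Proof of the Existence Theorem
7. Applications

## 1. K3 Surfaces

Let $\Lambda$ be the even unimodular lattice of signature $(3,19)$. The oriented positive 3-planes in $\Lambda_{\mathbb R}$ form two components; fix one of them. A *marking* of a 4-manifold $V$ is an isometry $H^2(V;\mathbb Z)\cong\Lambda$.

A symplectic form $\sigma$ on a marked $V$ is *standard* if it tames a K3 complex structure whose holomorphic 2-form $\Omega$ gives a frame $([\sigma],[\mathrm{Re}\,\Omega],[\mathrm{Im}\,\Omega])$ in the chosen component. This is an open condition on closed 2-forms. We use the following consequence of the Torelli theorem.

**Theorem 1.1** ([To, Section 2]). *Every $\kappa\in\Lambda_{\mathbb R}$ with $\kappa^2>0$ is the class of a standard form on a marked K3 surface. Two standard forms with the same class are related by a symplectomorphism that preserves the markings.*

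We also need two facts about lattices. Let $U$ denote the hyperbolic plane.

**Theorem 1.2** ([N, 1.13.5 and 1.14.4]).

(a) *An even, indefinite, nondegenerate lattice of rank $k$ whose discriminant group has at most $k-3$ generators has $U$ as an orthogonal summand.*

(b) *Two primitive embeddings in $\Lambda$ of an even lattice of signature $(1,r)$, $r\le3$, differ by an isometry of $\Lambda$.*

If $L\subset\Lambda$ is primitive and nondegenerate, the discriminant group of $L^\perp$ has at most $\operatorname{rank}L$ generators. So (a) applies to $L^\perp$ when $L$ has rank at most 5 and at most two positive eigenvalues.

**Lemma 1.3.** *Suppose that $\Gamma\in\Lambda$ and $\kappa\in\Lambda_{\mathbb R}$ satisfy*
$$\Gamma^2\ge-2,\qquad \kappa^2>0,\qquad \kappa\cdot\Gamma>0,\qquad (\kappa\cdot\Gamma)^2>\kappa^2\,\Gamma^2,$$
*and that $\Lambda\cap(\mathbb R\kappa+\mathbb R\Gamma)=\mathbb Z\Gamma$. Then for every standard form in the class $\kappa$, the class $\Gamma$ is dual to a connected embedded symplectic surface of genus $1+\Gamma^2/2$.*

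**Proof.** The plane spanned by $\kappa$ and $\Gamma$ has signature $(1,1)$, so its complement has signature $(2,18)$. By Baire's theorem the complement contains a positive 2-plane orthogonal to no lattice vectors except the multiples of $\Gamma$. Orient it so that, together with $\kappa$, it lies in the chosen component. No vector of square $-2$ is orthogonal to both this 2-plane and $\kappa$. By the surjectivity of the refined period map [BPV, VIII.14.1], there is a marked K3 surface with this period and with Kähler class $\kappa$. Its Picard group is $\mathbb Z\Gamma$.

Since $\kappa\cdot\Gamma>0$, Riemann–Roch shows that $\Gamma$ is effective. Every curve in this class is reduced and irreducible. If $\Gamma^2=-2$ the curve is a smooth sphere. If $\Gamma^2=0$ it moves and distinct members are disjoint, so there are no base points. If $\Gamma^2>0$ there are no base points by [SD]. In each case we obtain a smooth connected complex curve of the stated genus. Theorem 1.1 carries it to any other standard form in the class $\kappa$. $\square$

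## 2. Inflating and Blowing Up

An *anticanonical pair* $(Z,V)$ is a closed symplectic 6-manifold $(Z,\omega)$ with a marked K3 surface $V$ dual to $c_1=c_1(Z)$, such that $\omega|_V$ is standard. The normal bundle of $V$ has Euler class $e=c_1|_V$.

**Lemma 2.1.** *Let $\kappa=[\omega|_V]$, and suppose that $(\kappa+\tau e)^2>0$ for $0\le\tau\le\tau_0$. Then $\omega$ can be deformed to a form in the class $[\omega]+\tau_0c_1$ for which $(Z,V)$ is again an anticanonical pair.*

**Proof.** By Theorem 1.1 and openness, we can subdivide $[0,\tau_0]$ so that on each piece the classes $\kappa+\tau e$ are represented by an affine path of standard forms. It suffices to treat one piece. By the uniqueness in Theorem 1.1 we may assume that the path is $\sigma+\tau\theta$, where $\sigma=\omega|_V$ and $[\theta]=e$.

Let $\Sigma\to V$ be the normal circle bundle, and let $\vartheta$ be a connection form of period one with $d\vartheta=-\theta$. By the symplectic neighborhood theorem, a punctured neighborhood of $V$ is $\Sigma\times(-\varepsilon,0)$ with the form
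$$\sigma+\tau\theta-d\tau\wedge\vartheta .$$
The same formula is symplectic on $\Sigma\times(-\varepsilon,\tau_0]$. Attach this longer collar and collapse the circles at $\tau=\tau_0$. A radial diffeomorphism identifies the result with $(Z,V)$. The class has increased by $\tau_0\,\mathrm{PD}[V]$, and the new form on $V$ is $\sigma+\tau_0\theta$. Varying $\tau_0$ gives the deformation. $\square$

**Lemma 2.2.** *Let $\Gamma\subset V$ be a connected embedded symplectic surface. Let $\pi:\tilde Z\to Z$ be the blow-up along $\Gamma$, with exceptional class $E$, and identify $V$ with its proper transform. For all small $\varepsilon>0$, the class $\pi^*[\omega]+\varepsilon(\pi^*c_1-E)$ contains a form for which $(\tilde Z,V)$ is an anticanonical pair. Moreover $c_1(\tilde Z)=\pi^*c_1-E$ and $E|_V=\Gamma$.*

**Proof.** Identify a neighborhood of $\Gamma$ with its normal bundle $N_1\oplus N_2$, in such a way that $V$ corresponds to $N_1$. Hermitian connections on the $N_i$ and a complex structure on $\Gamma$ define an almost complex structure that is tamed by $\omega$ near $\Gamma$. Extend it to a tame structure on $Z$. The fiberwise blow-up inherits an almost complex structure $J$ for which $\pi$ is holomorphic. Its first Chern class is $\pi^*c_1-E$, which is dual to the proper transform, and $E$ meets the proper transform transversally along $\Gamma$.

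Choose a closed form $\eta$ in the class $\pi^*c_1-E$ that is positive on the exceptional lines. We have $\pi^*\omega(v,Jv)\ge0$, with equality only when $v$ is tangent to an exceptional line. By compactness $\pi^*\omega+\varepsilon\eta$ tames $J$ for small $\varepsilon$. Its restriction to $V$ is $\omega|_V+\varepsilon\eta|_V$, which is standard by openness. $\square$

An anticanonical pair has $c_1c_2=c_2(V)=24$. Its Riemann–Roch polynomial is therefore
$$R_Z(D)=\tfrac16D^3+\tfrac14D^2c_1+\tfrac1{12}D(c_1^2+c_2)+1,\qquad D\in H^2(Z).$$
Direct expansion gives
$$R_Z(-c_1-D)=-R_Z(D),\qquad R_Z(D)-R_Z(D-c_1)=2+\tfrac12(D|_V)^2. \tag{2.1}$$
The Chern classes of a symplectic blow-up obey the same formulas as in algebraic geometry [GP]. Thus $\pi^*D\cdot c_2(\tilde Z)=Dc_2+D\cdot\Gamma$, while $\pi^*D\cdot c_1(\tilde Z)^2=Dc_1^2-D\cdot\Gamma$. Hence
$$R_{\tilde Z}(\pi^*D)=R_Z(D). \tag{2.2}$$

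## 3. The Topology of the Sum

For a spin 6-manifold $X$ put
$$\chi_X(u)=\tfrac16u^3-\tfrac1{24}\,p_1(X)\cdot u,\qquad u\in H^2(X;\mathbb Z).$$
Wall's theorem [W, Theorem 5] concerns closed, oriented, simply connected spin 6-manifolds with torsion-free homology. For these $\chi_X$ is integer-valued. If two of them have the same $b_3$, then any isomorphism of second cohomology groups that preserves $\chi_X$ is induced by an orientation-preserving diffeomorphism. (Wall's proof builds the diffeomorphism from corresponding bases; see also [Z].)

**Proposition 3.1.** *Let $(Z,V)$ and $(Y,V)$ be simply connected anticanonical pairs with torsion-free homology. Suppose that they induce the same symplectic class on $V$, that their normal classes are opposite and primitive, and that restriction $H^2(Z;\mathbb Z)\to\Lambda$ is an isomorphism. Then the sum $X'=Z\#_VY$ has the following properties.*

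(a) *It is simply connected, its homology is torsion-free, and $c_1(X')=0$.*

(b) *Restriction to $Y\setminus V$ is an isomorphism $H^2(X';\mathbb Z)\cong H^2(Y;\mathbb Z)/\mathbb Zc_1$. Over $\mathbb R$ it takes the symplectic class of $X'$ to that of $Y$.*

(c) *If $u\in H^2(X')$ corresponds to $D'\in H^2(Y)$, and $D\in H^2(Z)$ satisfies $D|_V=D'|_V$, then*
$$\chi_{X'}(u)=R_Z(D)-R_Y(-D').$$

**Proof.** Theorem 1.1 provides the identification of the two copies of $V$ needed to form the sum. Since $e$ is primitive, the circle bundle $\Sigma$ is simply connected and $H^2(\Sigma)=\Lambda/\mathbb Ze$. By van Kampen's theorem $Z\setminus V$, $Y\setminus V$ and $X'$ are simply connected.

Because $H^1(V)=0$, the Gysin sequence shows that $H^2(Z\setminus V)=H^2(Z)/\mathbb Zc_1$ and that $H^3(Z\setminus V)$ is torsion-free. The same holds for $Y$. By hypothesis $H^2(Z\setminus V)\to H^2(\Sigma)$ is an isomorphism. The Mayer–Vietoris sequence then gives (b), and it embeds $H^3(X')$ in $H^3(Z\setminus V)\oplus H^3(Y\setminus V)$. So $H^3(X')$ is torsion-free. By universal coefficients and duality, all the homology is torsion-free.

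Now let $\mathcal Z$ be the family of [IP, Theorem 2.1], with general fiber $X'$ and central fiber $Z\cup_VY$. It retracts onto the central fiber, and $[X']=[Z]+[Y]$ in $H_6(\mathcal Z)$. Classes in $H^2(\mathcal Z)$ are pairs $(D,D')$ that agree on $V$. The normal bundle of $X'$ is trivial, while those of $Z$ and $Y$ have first Chern class $-\mathrm{PD}[V]$ (cf. [IP, Lemma 2.2]). It follows that $c_1(\mathcal Z)=0$, and hence $c_1(X')=0$.

The two copies of $V$ have opposite normal classes, so
$$D^2c_1(Z)=D'^2c_1(Y),\qquad Dc_1(Z)^2=-D'c_1(Y)^2.$$
Evaluating on $[X']$ and using the second of these equations gives
$$u^3=D^3+D'^3,\qquad p_1(X')\cdot u=-2Dc_2(Z)-2D'c_2(Y).$$
Together these four equations give (c). $\square$

For the rest of the paper fix $X$ and $a$ as in the Existence Theorem. Write
$$H=H^2(X;\mathbb Z),\qquad r=\operatorname{rank}H,\qquad b_3(X)=2g,\qquad n=21-r,\qquad c=-\tfrac12p_1(X)\in H^*.$$
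Let $H'=H\oplus\mathbb Zx$, with elements $w=u+tx$. We regard functions on $H$ as functions on $H'$ that do not depend on $t$.

Let $Y$ be the product of $\mathbb P^1$ with the blow-up of $\mathbb P^2$ at $r-1$ points. This is a toric Fano threefold with $b_2=r+1$ and primitive $c_1$. Fix a smooth anticanonical surface $V\subset Y$. By the Lefschetz and Hodge index theorems, $H^2(Y;\mathbb Z)$ embeds in $H^2(V;\mathbb Z)$ as a primitive sublattice of signature $(1,r)$.

For $m\in H^*$ define polynomials on $H'$ by
$$B_m=\tfrac16(t-m)(t-m+1)(2t-2m+1),\qquad T_m=\tfrac12(t-m)(t-m+1).$$

The next definition collects the numerical data of the construction. The $i$th blow-up will take place at time $m_i(a)$, along a curve of area $\alpha_i(a)$. After it, $Q_i$ will be the pullback to $H'$ of the intersection form of $V$.

**Definition 3.2.** Consider isomorphisms $\psi_0,\psi_1:H'\to H^2(Y;\mathbb Z)$ that send $x$ to $c_1(Y)$, together with $m_i,\alpha_i\in H^*$ and $\nu_i\in\mathbb Z$ for $1\le i\le n$. Put $\mu_i=t-m_i$, $t_i=m_i(a)$, and
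$$Q_0(w)=\psi_0(w)^2c_1,\qquad Q_i=Q_{i-1}+2\nu_i\mu_i^2-2\alpha_i\mu_i .$$
These data form a *schedule* if the following hold.

(S1) They satisfy the *matching equation*
$$R_Y\circ\psi_0+\sum_{i=1}^n(\nu_iB_{m_i}-\alpha_iT_{m_i})-R_Y\circ\psi_1=\chi_X. \tag{3.1}$$

(S2) We have $t_1<\dots<t_n$, and $Q_i(a+tx)>0$ for $t_i\le t\le t_{i+1}$. The classes $\psi_0(a+t_1x)$ and $-\psi_1(a+t_nx)$ are Kähler. Every $\alpha_i(a)$ is positive, and $\alpha_1(a)^2>2g\,Q_0(a+t_1x)$.

(S3) Each $Q_i$ is nondegenerate and has at most two positive eigenvalues.

(S4) For some $j$ with $r+4\le j\le n-2r-1$, the forms $\mu_j,\dots,\mu_{j+r}$ are a basis of $(H')^*$.

Let $\Delta P(w)=P(w)-P(w-x)$. Then $\Delta B_m=(t-m)^2$ and $\Delta T_m=t-m$. Applying $\Delta$ to (3.1) and using (2.1), we find
$$Q_n(w)=\psi_1(w)^2c_1. \tag{3.2}$$

## 4. Solving the Matching Equation

The aim of this section is to prove the following.

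**Proposition 4.1.** *A schedule exists.*

We begin with two lemmas about polynomials. Let $y_1,\dots,y_r$ be a basis of $H^*$, and set
$$\mathcal A=\{0\}\cup\{y_l\}\cup\{y_l+y_{l'}: l\le l'\}.$$
Let $\mathcal W$ be the group of integer-valued polynomials $P$ on $H'$ of degree at most 3 with
$$P(0)=0,\qquad P(-x-w)=-P(w).$$
It contains $\chi_X$, every $B_m$, and every $\alpha T_m$ with $\alpha\in H^*$. By (2.1) it also contains $R_Y\circ\psi_1-R_Y\circ\psi_0$.

**Lemma 4.2.** *The polynomials $B_m$ and $\alpha T_m$, with $m\in\mathcal A$ and $\alpha\in H^*$, generate $\mathcal W$.*

**Proof.** If $P\in\mathcal W$, then $\Delta P$ is even, integer-valued, of degree at most 2, and zero at the origin. It is therefore a quadratic form with integer coefficients. Such forms are generated by $t^2$, $y_lt$ and $y_l(t-y_{l'})$. So after subtracting generators we may assume that $P$ is an odd integer-valued polynomial on $H$.

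Expand $P$ in products of binomial coefficients. Its cubic part is an integer combination of terms $y^3/6$, $y^2y'/2$ and $yy'y''$ in distinct coordinates. Since $P$ has no $yy'$ term, the coefficients of $y^2y'/2$ and $yy'^2/2$ have the same parity. For any coordinates $y,y',y''$, distinct or not,
$$
\begin{aligned}
y''\,(T_0-T_y-T_{y'}+T_{y+y'})&=yy'y'',\\
y'(T_y-T_0)-y\,(T_{y'}-T_0)&=\tfrac12(y^2y'-yy'^2),\\
B_y-B_0+y\,(T_0+T_y)&=\tfrac16(y^3-y).
\end{aligned}
$$
These identities reduce $P$ to an integral linear form. Finally, $y=y^3-6\cdot\frac16(y^3-y)$. $\square$

Let $b\in H_{\mathbb R}$ have coordinates $b_1=1$ and $b_l\in[\frac12,1]$. For $P\in\mathcal W_{\mathbb R}$, let $P_b(s,t)=P(sb+tx)$, and let $P^{\rm lin}$ be the linear part of $u\mapsto P(u)$. Denote by $\|P\|_b$ the largest absolute value of a coefficient of $P_b$ or $P^{\rm lin}$. This is only a seminorm, and the other coefficients of $P$ may be arbitrarily large.

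**Lemma 4.3.** *There is a constant $C$, depending only on $r$, such that every $P\in\mathcal W$ can be written as*
$$P=\sum_{m\in\mathcal A}(\nu_mB_m-\alpha_mT_m)$$
*with $\nu_m\in\mathbb Z$, $\alpha_m\in H^*$, and $|\nu_m|+|\alpha_m(b)|\le C(1+\|P\|_b)$.*

**Proof.** By Lemma 4.2 the integral solutions form a coset of a fixed lattice. Every real solution therefore lies within a fixed distance of an integral one. So it suffices to find a real solution that satisfies the estimate.

Put $P'=P_b(y_1,t)$ and $L=(P-P')^{\rm lin}$. All coefficients of $P'+L\in\mathcal W_{\mathbb R}$ are bounded by a multiple of $\|P\|_b$. A fixed linear right inverse takes care of this part.

The remainder $P''=P-P'-L$ vanishes on the plane spanned by $b$ and $x$, and $(P'')^{\rm lin}=0$. With $\sigma_l=y_l-b_ly_1$, we can write
$$P''=\sum_{l\ge2}\sigma_lG_l,\qquad \deg G_l\le2 .$$
After averaging we have $G_l(-x-w)=G_l(w)$. The vanishing of the linear part gives $G_l(0)=0$. A polynomial with these two properties is determined by its quadratic part. The $T_m$ have both properties, and the squares $(t-m)^2$, $m\in\mathcal A$, span the quadratic forms. So each $G_l$ is a real combination of these $T_m$. This represents $P''$ with $\nu_m=0$ and $\alpha_m(b)=0$. $\square$

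Next we choose the basis.

**Lemma 4.4.** *For arbitrarily small $\delta>0$ there is a basis of $H^*$ such that*
$$\delta=y_1(a)>\dots>y_r(a)>\delta/2,$$
*the elements of $\mathcal A$ take distinct values at $a$, and $c$ is a nonnegative combination of $y_1$ and $y_2$.*

**Proof.** We have $c(a)>0$, and $a$ is irrational. So $c$ lies in a primitive rank two sublattice of $H^*$ on which evaluation at $a$ is injective. Take a basis of this sublattice, positive at $a$, whose first element is proportional to $c$. Repeatedly subtract the element with the smaller value from the other one.

Throughout this Euclidean algorithm $c$ remains a nonnegative combination of the basis. The values tend to zero, and infinitely often the larger is less than twice the smaller. This gives $y_1$ and $y_2$. If $r=3$, complete them to a basis and add to $y_3$ a combination of $y_1$ and $y_2$. The possible values of $y_3(a)$ are dense, so the remaining conditions can be met. $\square$

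**Proof of Proposition 4.1.** Take a basis as in Lemma 4.4 and put $b=a/\delta$. The coefficients of $c$ are $O(\delta^{-1})$. Here and below, implied constants do not depend on $\delta$ or on the basis.

*The ends.* Fix an isomorphism $\psi:\mathbb Z^r\oplus\mathbb Zx\to H^2(Y;\mathbb Z)$ with $\psi(x)=c_1$. Identify $H$ with $\mathbb Z^r$ by the basis, and set
$$\psi_0=\psi+k\,y_1c_1,\qquad \psi_1=\psi-k\,y_1c_1 .$$
Since $c_1$ is ample and $b$ is bounded, we can fix the integer $k$, independently of $\delta$, with the following property. For $-2\delta\le t\le4\delta$, the classes $\psi_0(a+tx)$ and $-\psi_1(a+tx)$ are Kähler, and their restrictions to $V$ have square at least $\delta^2$. Then $R_Y\circ\psi_1-R_Y\circ\psi_0$ is a fixed polynomial in the coordinates.

*The times.* Let the $m_i$ consist of

- the elements of $\mathcal A$;
- the four forms $-2y_1,\,-y_1,\,3y_1,\,4y_1$;
- $n-4-|\mathcal A|$ further elements of $H^*$ whose values at $a$ are distinct and lie in $(-\delta,0)$.

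There are nine further elements if $r=2$ and four if $r=3$. Order the $m_i$ by their values at $a$, and put $\lambda_i=m_i(b)\in[-2,4]$. The forms $0,y_r,\dots,y_1$ occupy the positions $j,\dots,j+r$, where $j=12$ if $r=2$ and $j=7$ if $r=3$. Thus (S4) holds.

Define two integer vectors $\beta,\beta'$ by the following table, with all other entries zero.

| $i$ | $1$ | $2$ | $j+r$ | $n-1$ | $n$ |
|---|---|---|---|---|---|
| $m_i$ | $-2y_1$ | $-y_1$ | $y_1$ | $3y_1$ | $4y_1$ |
| $\beta_i$ | $2$ | $-3$ | $0$ | $3$ | $-2$ |
| $\beta'_i$ | $4$ | $-9$ | $10$ | $-9$ | $4$ |

Both are orthogonal to $(1)$, $(\lambda_i)$ and $(\lambda_i^2)$, and $\sum\beta_i\lambda_i^3=-60$. Hence
$$\sum\beta_iT_{m_i}=\sum\beta_i'T_{m_i}=0,\qquad \sum\beta_iB_{m_i}=20\,y_1^3. \tag{4.1}$$

*The matching equation.* Put $A=c(b)/n$. Choose real numbers $\nu_i'=O(\delta^{-1})$, supported where $m_i\in\{0,y_1,y_2,2y_1\}$, such that
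$$\sum\nu_i'=0,\qquad \sum\nu_i'm_i=-\tfrac12c,\qquad \sum\nu_i'\lambda_i^2=-A\sum\lambda_i .$$
The first two equations are solved using $0,y_1,y_2$. The third is solved by adding a multiple of $(1,-2,1)$ at $0,y_1,2y_1$.

With $\tau=t+\frac12$ we have
$$B_m=\tfrac13(\tau-m)^3-\tfrac1{12}(\tau-m),\qquad T_m=\tfrac12(\tau-m)^2-\tfrac18 .$$
Expanding, we see that $F=\sum(\nu_i'B_{m_i}-Ay_1T_{m_i})$ satisfies
$$F^{\rm lin}=\tfrac1{12}c,\qquad F_b=\theta s^3+\tfrac1{12}c(b)\,s,\qquad\theta=O(\delta^{-1}).$$
Define $N$ by $\theta+20N=a^3/(6\delta^3)$. Then
$$N=\frac{a^3}{120\,\delta^3}+O(\delta^{-1}),\qquad \Big\|\chi_X-F-N\sum\beta_iB_{m_i}\Big\|_b=0 .$$

Round $A$ and the numbers $\nu_i'+N\beta_i$ to the nearest integers. This changes the seminorm by $O(1)$. Indeed the $\lambda_i$ are bounded, the terms $y_1T_{m_i}$ have no linear part, and no $B_{m_i}$ occurs for the further elements. Now apply Lemma 4.3 to the remaining error in (3.1). The result is an integral solution of (3.1) with
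$$\nu_i=N\beta_i+O(\delta^{-1}),\qquad \alpha_i(a)=\frac{c(a)}n+O(\delta). \tag{4.2}$$

*The signatures.* By (4.1), replacing $\alpha_i$ with $\alpha_i+\beta_i\sigma+\beta_i'\sigma'$ preserves (3.1) for any $\sigma,\sigma'\in H^*$. It also preserves (4.2) if $\sigma(b)$ and $\sigma'(b)$ are bounded. For $2\le i\le n-2$ it replaces $Q_i$ by
$$Q_i+2\sigma\,(t-y_1)-2\sigma'\ell_i, \tag{4.3}$$
where $\ell_i=-5t-y_1$ for $i<j+r$ and $\ell_i=5t-11y_1$ otherwise.

For a large integer $R$ take $\sigma=Ry_2-\lfloor Rb_2\rfloor y_1$. Then $\sigma=R\sigma_2+O(1)$ and $0\le\sigma(b)<1$. If $r=3$, define $\sigma'$ in the same way from $y_3$. If $r=2$, take $\sigma'=dy_1$, with $d\in\{0,\dots,n\}$ chosen so that $Q_i(b+x)+12d\neq0$ for $2\le i\le n-2$. We let $R\to\infty$ with $\delta$ fixed.

We use an elementary fact. Let $\ell,\ell'$ be independent linear forms, and suppose that $Q$ is nondegenerate of signature $(p,q)$ on their common kernel. Then for large $R$ the form $Q+\ell\cdot(R\ell'+O(1))$ is nondegenerate of signature $(p+1,q+1)$. To see this, rescale the coordinates $\ell$ and $\ell'$ by $R^{-1/2}$.

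First let $2\le i\le n-2$. If $r=3$, the forms $\sigma_2,\sigma_3,t-y_1,\ell_i$ are independent. Dividing (4.3) by $R$ shows that its signature is $(2,2)$ for large $R$. If $r=2$, the common kernel of $\sigma_2$ and $t-y_1$ is spanned by $b+x$. There (4.3) has the nonzero value $Q_i(b+x)+12d$, so its signature is $(2,1)$ or $(1,2)$.

The new $Q_1$ has the form $Q_0+\mu_1(R\ell'+O(1))$, where $\ell'\in H^*_{\mathbb R}$ is nonzero and $\ell'(a)=0$. The form $Q_0$ has signature $(1,r)$. The common kernel of $\mu_1$ and $\ell'$ contains the $Q_0$-positive vector $a+t_1x$, so $Q_0$ is nondegenerate on it. Thus $Q_1$ has signature $(2,r-1)$. By (3.2), the same argument applies to $Q_{n-1}$. This gives (S3).

*Positivity.* For $t_i\le t\le t_{i+1}$ set
$$\zeta(t)=2\sum_{l\le i}\beta_l(t-t_l)^2 .$$
This equals $4(t-t_1)^2$ on $[t_1,t_2]$ and $4(t_n-t)^2$ on $[t_{n-1},t_n]$. In between it equals $12\delta^2-2(t-\delta)^2$. Hence $\zeta(t)\ge\rho^2$, where $\rho=\min(t-t_1,\,t_n-t)$.

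Sum the recursion for $Q_i$ from either end and use (4.2). This gives
$$
\begin{aligned}
Q_i(a+tx)&=Q_0(a+tx)+N\zeta(t)+O(t-t_1)\\
&=Q_n(a+tx)+N\zeta(t)+O(t_n-t).
\end{aligned}
$$
Therefore
$$Q_i(a+tx)\ \ge\ \delta^2+N\rho^2-C\rho\ \ge\ \delta^2-\frac{C^2}{4N}.$$
Since $a^3>0$, the number $N$ is positive and of order $\delta^{-3}$. So the right side is positive for small $\delta$. Since $c(a)>0$ and $Q_0(a+t_1x)=O(\delta^2)$, the conditions on the $\alpha_i(a)$ follow from (4.2). This gives (S2). $\square$

## 5. Choosing the Curves

Fix a schedule and a marking of $V\subset Y$. Let $h_0:H'\to\Lambda$ be the primitive embedding $w\mapsto\psi_0(w)|_V$. Given $\Gamma_1,\Gamma_2,\ldots\in\Lambda$, define
$$h_i(w)=h_{i-1}(w)-\mu_i(w)\,\Gamma_i .$$

**Proposition 5.1.** *There are $\Gamma_1,\dots,\Gamma_n\in\Lambda$, with $\Gamma_1^2=2g-2$ and $\Gamma_i^2=-2$ for $i>1$, such that*
$$\Gamma_i\cdot h_{i-1}=\alpha_i+\big(\tfrac12\Gamma_i^2-\nu_i\big)\mu_i \tag{5.1}$$
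*as linear forms on $H'$, and such that, as a group,*
$$\Lambda=h_0(H')\oplus\mathbb Z\Gamma_1\oplus\dots\oplus\mathbb Z\Gamma_n .$$

Note that (5.1) implies $h_i(w)^2=Q_i(w)$.

**Proof.** Let $\mathcal P$ be the set of primes that divide the discriminant of some $Q_i$. It is finite by (S3). Write $M_i=h_i(H')$, and let $S_i$ be the span of $M_0$ and $\Gamma_1,\dots,\Gamma_i$. We choose the $\Gamma_i$ in order, subject to (5.1) and the following conditions.

(a) $S_i$ is primitive of rank $r+1+i$.

(b) If $i<n$, then $S_i^\perp$ contains a vector of negative square.

(c) If $i\ge r+4$ and $p\in\mathcal P$, then $\Gamma_i\notin M_{i-1}+S_{i-1}^\perp$ modulo $p$.

Conditions (a) and (b) hold for $i=0$, and (a) for $i=n$ is the required decomposition. Suppose that $\Gamma_1,\dots,\Gamma_{i-1}$ have been chosen. Put $S=S_{i-1}$ and $M=M_{i-1}$. Then $M$ is a direct summand of $S$, so it is primitive.

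We claim that $S^\perp\not\subset M$ modulo each $p\in\mathcal P$. This is clear if the rank $n-i+1$ of $S^\perp$ exceeds $r+1$. Otherwise $i-1\ge n-r-1\ge j+r$. In that case consider
$$K_l=\{w\in H'\otimes\mathbb F_p:\ h_l(w)\in S_l^\perp\otimes\mathbb F_p\}.$$
If $r+4\le l\le i-1$ and $w\in K_l$, then (c) forces $\mu_l(w)=0$, and hence $w\in K_{l-1}$. So an element of $K_{i-1}$ is killed by $\mu_j,\dots,\mu_{j+r}$, and it vanishes by (S4). Thus $M\cap S^\perp=0$ modulo $p$, which proves the claim.

Every residue class in $S^\perp$ meets the open cone of negative vectors. By the Chinese remainder theorem there is a negative $\phi\in S^\perp$ lying outside $M$ modulo every $p\in\mathcal P$. After dividing by an integer prime to $\mathcal P$, we may assume that $\phi$ is primitive. For $p\notin\mathcal P$ the form on $M$ is nondegenerate modulo $p$, so $\phi\notin M$ modulo these primes as well. Therefore
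$$L=M\oplus\mathbb Z\phi$$
is primitive. It is nondegenerate of rank $r+2\le5$, with at most two positive eigenvalues. By Theorem 1.2(a), $L^\perp=U\oplus L'$. Let $f,f'$ be the isotropic basis of $U$, with $f\cdot f'=1$.

Since $L$ is primitive and $\Lambda$ is unimodular, there is a $\gamma_0\in U^\perp$ with $\gamma_0\cdot\phi=1$ whose pairing with $M$ is the one prescribed by (5.1). For $\gamma\in L'$ put
$$\Gamma(\gamma)=\gamma_0+\gamma+f+\tfrac12\big(\Gamma_i^2-(\gamma_0+\gamma)^2\big)f',$$
where $\Gamma_i^2$ denotes the prescribed square. Each $\Gamma(\gamma)$ has this square and satisfies (5.1). It also gives (a), because $\phi\perp S$ and $\Gamma(\gamma)\cdot\phi=1$.

To obtain (b) and (c) we use the following observation, valid over $\mathbb F=\mathbb Q$ and $\mathbb F=\mathbb F_p$.

$(*)$ *If $\xi\in\Lambda\otimes\mathbb F$ and $\xi\cdot\Gamma(\gamma)$ does not depend on $\gamma$, then $\xi\in(L\oplus\mathbb Zf')\otimes\mathbb F$.*

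Indeed, taking second differences gives $(\xi\cdot f')(\gamma\cdot\gamma')=0$ for all $\gamma,\gamma'\in L'$. The form on $L'$ is nonzero over $\mathbb F$, since $L'$ has rank at least 15 and its discriminant group has at most 5 generators. So $\xi\cdot f'=0$, and then $\xi\perp L'$. The annihilator of $L'\oplus\mathbb Zf'$ is $(L\oplus\mathbb Zf')\otimes\mathbb F$, which proves $(*)$.

Suppose that $i\ge r+4$ and $p\in\mathcal P$. Since $f'\cdot\Gamma(\gamma)=1$, observation $(*)$ shows that the vectors orthogonal to every $\Gamma(\gamma)$ modulo $p$ form a space of dimension at most $r+2$. The vectors of $S\otimes\mathbb F_p$ orthogonal to $M$ form a space of dimension at least $i-1\ge r+3$. So one of the latter pairs nontrivially with some $\Gamma(\gamma)$. It annihilates $M+S^\perp$, and therefore $\Gamma(\gamma)$ satisfies (c) at $p$. This property depends only on $\gamma$ modulo $p$. Hence (c) holds for all $\gamma$ in some coset of a finite index subgroup of $L'$.

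Finally suppose that $i<n$. Choose a nonzero $\phi'\in S^\perp$ orthogonal to $\phi$. Before defining $\Gamma(\gamma)$, we may label $f$ and $f'$ so that $\phi'$ is not proportional to $f'$. Since $\phi'\in L^\perp$, observation $(*)$ shows that $d(\gamma)=\phi'\cdot\Gamma(\gamma)$ is a nonconstant polynomial. It is therefore unbounded on the coset. The vector $d(\gamma)\phi-\phi'$ is orthogonal to $S$ and to $\Gamma(\gamma)$, and its square is negative when $|d(\gamma)|$ is large. Taking $\Gamma_i=\Gamma(\gamma)$ for such a $\gamma$ completes the induction. $\square$

## 6. Proof of the Existence Theorem

Take a schedule from Proposition 4.1. Let $Z_0=Y$, with a Kähler form in the class $\psi_0(a+t_1x)$. Mark $V$ so that this form is standard, and choose the $\Gamma_i$ by Proposition 5.1.

We construct anticanonical pairs $(Z_i,V)$, where $Z_i$ is the blow-up of $Z_{i-1}$ along a surface dual to $\Gamma_i$ in $V$. Omitting pullbacks from the notation, define
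$$\Psi_i:H'\to H^2(Z_i;\mathbb Z),\qquad \Psi_i(w)=\psi_0(w)-\sum_{l\le i}\mu_l(w)E_l .$$
Then $\Psi_i(x)=c_1(Z_i)$ and $\Psi_i(w)|_V=h_i(w)$.

Suppose that $Z_{i-1}$ has been given a form in the class $\Psi_{i-1}(a+t_ix)$. Its restriction to $V$ has class $\kappa=h_{i-1}(a+t_ix)$, and
$$\kappa^2=Q_{i-1}(a+t_ix),\qquad \kappa\cdot\Gamma_i=\alpha_i(a).$$
By (S2), the inequalities in Lemma 1.3 hold. The sublattice $h_{i-1}(H')\oplus\mathbb Z\Gamma_i$ is primitive. So if $\lambda\kappa+\lambda'\Gamma_i$ is integral, then $\lambda a$ and $\lambda'$ are integral. This forces $\lambda=0$, because $a$ is irrational.

Lemma 1.3 therefore provides the surface. Blowing it up by Lemma 2.2 gives a form on $Z_i$ in the class $\Psi_i(a+(t_i+\varepsilon)x)$. If $i<n$, Lemma 2.1 and (S2) allow us to move this class to $\Psi_i(a+t_{i+1}x)$ and continue.

We arrive at $Z=Z_n$, with a form in the class $\Psi_n(a+t_*x)$, where $t_*=t_n+\varepsilon$. It is simply connected with torsion-free homology. By Proposition 5.1, restriction $H^2(Z;\mathbb Z)\to\Lambda$ is an isomorphism.

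For small $\varepsilon$, give a second copy of $Y$ a Kähler form in the class $-\psi_1(a+t_*x)$. By (3.2), the maps $h_n$ and $w\mapsto-\psi_1(w)|_V$ are primitive embeddings of the same lattice. By Theorem 1.2(b) we can mark this copy of $V$ so that they coincide. The orthogonal complement of the image contains a summand $U$, and changing the marking by $-1$ on $U$ interchanges the two components of positive 3-planes. So we may also assume that the Kähler form is standard on $V$.

The two sides now induce the same symplectic class on $V$. Their normal classes are $h_n(x)$ and $-h_n(x)$. Proposition 3.1 applies to
$$X'=Z\#_VY .$$
The map $u\mapsto-\psi_1(u)$ identifies $H$ with $H^2(Y)/\mathbb Zc_1=H^2(X';\mathbb Z)$. Under this identification the symplectic class of $X'$ is $a$.

It remains to identify $X'$. Consider the polynomial
$$R_{Z_i}\circ\Psi_i-R_{Z_{i-1}}\circ\Psi_{i-1}.$$
By (2.2) it vanishes where $\mu_i=0$. By (2.1) its image under $\Delta$ is
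$$\tfrac12(Q_i-Q_{i-1})=\nu_i\mu_i^2-\alpha_i\mu_i .$$
These two properties show that it equals $\nu_iB_{m_i}-\alpha_iT_{m_i}$. Proposition 3.1(c) and the matching equation now give
$$\chi_{X'}(u)=R_Z(\Psi_n(u))-R_Y(\psi_1(u))=\chi_X(u).$$

The Euler characteristic of $Y$ is $2r+4$. We have blown up one surface of genus $g$ and $n-1$ spheres. The Euler characteristic of $X'$ is therefore
$$2(2r+4)+(2n-2g)-48=2+2r-2g,$$
and so $b_3(X')=2g$. Finally, $X'$ is spin because $c_1(X')=0$. By Wall's theorem our identification of second cohomology groups is induced by a diffeomorphism $X\to X'$. The pullback of the symplectic form has class $a$ and $c_1=0$. $\square$

## 7. Applications

Throughout this section $X$ is a closed, oriented, simply connected spin 6-manifold with torsion-free homology and $b_2=2$ or $3$.

**Corollary 7.1.** *$X$ carries a symplectic form with $c_1=0$, except possibly when $p_1=0$ or when $u^3=(p_1\cdot u)\,q(u)$ for a positive semidefinite quadratic form $q$.*

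**Proof.** Suppose that $(p_1\cdot u)\,u^3<0$ for some real class $u$. Then $u$ or $-u$ satisfies (0.1). These inequalities define an open cone, so they hold for some irrational class, and the Existence Theorem applies.

Otherwise $(p_1\cdot u)\,u^3\ge0$ everywhere. If $p_1\ne0$, the cubic form then vanishes on the hyperplane $p_1\cdot u=0$. So it is the product of $p_1$ with a quadratic form, which must be positive semidefinite. $\square$

**Corollary 7.2.** *The classes of symplectic forms with $c_1=0$ meet the cone (0.1) in an open subset whose complement in the cone is a countable, possibly empty, union of rational rays.*

**Proof.** The set of such classes is open and invariant under positive scaling. By the Existence Theorem it contains every irrational class in the cone. $\square$

**Example 7.3.** The blow-up of $\mathbb{CP}^3$ at two points is diffeomorphic to $\#3\,\mathbb{CP}^3$. In the corresponding basis
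$$u^3=u_1^3+u_2^3+u_3^3,\qquad p_1\cdot u=4(u_1+u_2+u_3).$$
The irrational class $a=(-1,-1,\sqrt2)$ satisfies (0.1). So the smooth manifold underlying this toric variety also carries a symplectic form with $c_1=0$.
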